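\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\inj}{\mathsf{inj}}

\title{Switching Spectral Radius Bounds:\\ from i.i.d.\ to Random Regular Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the second eigenvalue of a uniformly random $d$-regular digraph in every degree. For any $1\le d\le n-1$, its modulus is $(1+o(1))\sqrt{d(1-d/n)}$ with high probability. This is the directed form of the conjectures of Alon and Vu. To our knowledge, the sharp upper bound was previously known only for subpolynomial degrees, and the matching lower bound only for growing degrees.

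The upper bound is a special case of a theorem on matrices with exchangeable rows, which assumes neither sparsity nor independence. It also gives the spectral gap of random Markov matrices under a second moment assumption, and that of a uniform doubly stochastic matrix. As an application of our bounds, we prove an Alon--Boppana theorem for fixed $d$: randomly permuting the rows of \emph{any} $d$-regular $0/1$ matrix gives a second eigenvalue of modulus $\sqrt d+o(1)$.
\end{abstract}

\section{Introduction}

A large matrix with i.i.d.\ centered entries of variance $1/n$ has spectral radius $1+o(1)$, and a finite variance is all that this requires \cite{BCG22}. The adjacency matrix of a random $d$-regular digraph is expected to behave in the same way. Once the trivial eigenvalue $d$ is set aside, the spectrum should reach the circle of radius $\sqrt{d(1-d/n)}$ and go no further. For undirected graphs, the corresponding statements are Alon's conjecture, proved by Friedman \cite{Fri08}, and Vu's extension of it to growing degrees (see \cite{Sar23,He24}).

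The directed question does not reduce to the undirected one. Bounding eigenvalues by singular values loses a factor of about $2$. There is also no deterministic lower bound in the style of Alon and Boppana, since every nontrivial eigenvalue of a de Bruijn digraph is zero \cite{Par20}. Both inequalities must therefore come from the randomness, and the entries of the matrix are dependent.

Our starting point is Xu's transfer of graph matrix norm bounds from independent edges to random regular graphs \cite{Xu24}. Under dependence, a centered edge that appears only once in a trace no longer makes the expectation vanish. Building on an estimate of Sarid \cite{Sar23}, Xu charges each such \emph{singleton} a factor $n^{-1/2}$. This pays for the extra vertices, and the i.i.d.\ analysis then goes through shape by shape. We bring this accounting to non-normal matrices. The constraint on row and column sums forces a vertex of degree one to merge with another vertex, at a cost of $n^{-1/2}$. The shapes that survive are those of a matrix with independent entries. We need this only for traces of fixed length, because an exact symmetry controls the rest of the characteristic polynomial.

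\paragraph{Works for Regular Digraphs and Stochastic Matrices}
Coste \cite{Cos21} proved the upper bound $\sqrt d+o(1)$ for fixed $d$. Bordenave, Qiu and Zhang \cite{BQZ20} extended it to sparse doubly stochastic matrices with exchangeable rows; theirs is the closest earlier result to ours. Coste, Lambert and Zhu \cite{CLZ24} treated sums of $n^{o(1)}$ independent permutation matrices. For polynomial degrees, singular values give $O(\sqrt d)$ \cite{TY19}. When $d\to\infty$, the lower bound follows from the circular law \cite{Coo19,LLTTY21}. For fixed $d$ it would follow from the conjectured oriented Kesten--McKay law \cite{BC12}, and we know of no earlier proof. Circular laws are also known for random Markov matrices \cite{BCC12} and uniform doubly stochastic matrices \cite{Ngu14}, but a circular law does not exclude outliers.

\paragraph{Previous Works for the Characteristic Polynomial}
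The strategy of proving that $\det(I-zM)$ has no zero in a disc, by bounding its coefficients and finitely many traces, is due to Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG22}. We bound the coefficients by Schur orthogonality on exterior powers. The analogous identity for Haar unitary matrices is known; see \cite{FK07}. Decay for singleton entries of a random permutation matrix also appears in \cite{BQZ20}. Our lower bound resamples the neighborhood of a vertex, in the spirit of the local resampling of \cite{BHY19}.

\paragraph{Distribution of Random $d$-Regular Digraphs $D_d(n)$}
We write $D_d(n)$ for the uniform distribution on $n\times n$ matrices with entries in $\{0,1\}$ whose row and column sums all equal $d$. As in \cite{Coo19,LLTTY21}, loops are allowed. This matters to us, since it makes the distribution invariant under permuting the rows. If a matrix $Q$ has constant row sums $c$, we write $\lambda(Q)$ for the largest modulus of an eigenvalue after one copy of $c$ is removed.

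\subsection{Informal Statement of Our Results}

\begin{theorem}[Informal of Theorem~\ref{thm:digraph}]
For every $1\le d\le n-1$, a matrix $A\sim D_d(n)$ has $\lambda(A)=(1+o(1))\sqrt{d(1-d/n)}$ with high probability.
\end{theorem}

This rests on two results about a \emph{deterministic} matrix with randomly permuted rows.

\begin{theorem}[Informal of Theorems~\ref{thm:upper} and~\ref{thm:lower}]
Let $Q$ have constant row sums and let $P$ be a uniform permutation matrix. Suppose that, after centering, $Q$ is not dominated by a few entries, rows, columns or singular vectors. Then $\lambda(PQ)$ is at most $1+o(1)$ times the root mean square of the nontrivial singular values of $Q$. This is tight for every $d$-regular $0/1$ matrix $Q$ with $d$ fixed.
\end{theorem}

Appendix~\ref{app} treats Markov and doubly stochastic matrices. We give no rate for the $o(1)$ terms, and we do not identify the limiting spectral distribution for fixed $d$.

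\section{Spectral Radius Bounds for Matrices with Exchangeable Rows}

\subsection{Preliminaries of Centered Matrices and Shapes}

Throughout, $\pi$ is a uniform permutation of $[n]$ and $P[x,y]=1[y=\pi(x)]$. Thus row $x$ of $PQ$ is row $\pi(x)$ of $Q$. Let $J$ be the all-ones matrix and $\Pi=I-J/n$. We write $\|\cdot\|$ for the operator or Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm.

A matrix is \emph{centered} if all its row and column sums vanish. If $Q$ has constant row sums, then $\lambda(Q)$ is the spectral radius of $\Pi Q\Pi$. Since $P$ commutes with $\Pi$, the quantity $\lambda(PQ)$ is the spectral radius of $P\,\Pi Q\Pi$.

\begin{definition}[Flat matrix]\label{def:flat}
A sequence of complex $n\times n$ matrices $Q$ is \emph{$\theta$-flat}, where $\theta=\theta(n)>0$, if there are matrices $W$ with $\|\Pi(Q/\theta-W)\Pi\|_F=o(\sqrt n)$ such that
\begin{enumerate}
\item $\|W\|_F^2\le(1+o(1))n$;
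\item every entry of $W$ has modulus at most $1+o(1)$;
\item every row and column of $W$ has norm at most $n^{o(1)}$;
\item $\|W\|=o(\sqrt n)$.
\end{enumerate}
\end{definition}

Conditions 1--4 pass from $W$ to $\Pi W\Pi$. Indeed, centering does not increase $\|W\|$ or $\|W\|_F$, at most doubles the largest row or column norm, and changes each entry by at most $n^{-1/2+o(1)}$. So we may always take $W$ centered.

\begin{definition}[Shape and its value]
A \emph{shape} $H$ is a bipartite multigraph without isolated vertices. Its two sides are called row vertices and column vertices, and some edges may be marked. For a labeling $\phi:V(H)\to[n]$, an edge from a row vertex $u$ to a column vertex $v$ has weight $W[\phi(u),\phi(v)]$, conjugated if the edge is marked.

We write $\val(H)$ for the sum over all labelings of the product of the edge weights. We write $\inj(H)$ for the same sum over labelings that are injective on each side. A connected shape on two vertices is a \emph{bundle}.
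\end{definition}

\subsection{Main Theorem of Spectral Radius Bounds}

\begin{theorem}\label{thm:upper}
Let $Q$ have constant row sums and be $\theta$-flat. Put $B=\Pi Q\Pi/\theta$ and $f(z)=\det(I-zPB)$. For every $r<1$ and $\delta>0$ there is $c>0$ such that, for all large $n$,
\[
\Pr\Big[\min_{|z|\le r}|f(z)|\ge c\Big]\ge1-\delta .
\]
In particular, $\lambda(PQ)\le(1+o(1))\,\theta$ with high probability.
\end{theorem}

The bound also holds for $\lambda(Q)$ when $Q$ is random, has exchangeable rows, and satisfies the estimates of Definition~\ref{def:flat} in probability. To see this, note that $Q$ has the law of $PQ$ for an independent $P$. Pass to a subsequence along which the estimates hold almost surely, and condition on $Q$.

\begin{remark}
Conditions 2 and 4 cannot be dropped. Let $Q$ be block diagonal with an identity block and a block of entries $2/n$, each of size $n/2$. It satisfies the other conditions with $\theta=1/\sqrt2$, but a fixed point of $\pi$ in the first block gives $\lambda(PQ)=1$. Next let $Q=vv^\top/\sqrt n$ for a balanced sign vector $v$. Only condition 4 fails with $\theta=1$, and the eigenvalue $v^\top Pv/\sqrt n$ is asymptotically Gaussian.
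\end{remark}

\subsection{Bounding Coefficients: putting in the symmetry}

For a centered matrix $B$, set $m=n-1$ and $\sigma(B)=\|B\|_F/\sqrt m$, and write
\[
f(z)=\det(I-zPB)=\sum_{k=0}^{m}(-z)^k\Delta_k(B),\qquad R(z)=(I-zPB)^{-1}.
\]

\begin{lemma}\label{lem:schur}
Let $B,B'$ be centered and $\sigma=\sigma(B)$.
\begin{enumerate}
\item[(a)] $\E|\Delta_k(B)|^2\le\sigma^{2k}$ for every $k$.
\item[(b)] If $k$ is fixed and $\sigma(B),\sigma(B')\le2$, then $\E|\Delta_k(B)-\Delta_k(B')|^2=O(\|B-B'\|_F^2/n)$.
\item[(c)] If $u,v\perp\one$ and $r\sigma<1$, then
\[
\E\sup_{|z|\le r}\big|f(z)\,u^\top R(z)Pv\big|^2\le\frac{\|u\|^2\|v\|^2}{m(1-r\sigma)^4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $P$ and $B$ as operators on $\one^\perp$. Then $\Delta_k(B)=\Tr(\Lambda^kP\cdot\Lambda^kB)$. The representation $\Lambda^k(\one^\perp)$ of the symmetric group is irreducible for $0\le k\le m$ \cite[Proposition~3.12]{FH91}, and has dimension $\binom mk$. By Schur orthogonality, every operator $X$ on it satisfies
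\begin{equation}\label{eq:schur}
\E\,|\Tr(\Lambda^kP\cdot X)|^2=\|X\|_F^2\Big/\binom mk .
\end{equation}
The number $\|\Lambda^kB\|_F^2$ is the $k$-th elementary symmetric polynomial in the $m$ squared singular values of $B$. Maclaurin's inequality bounds it by $\binom mk\sigma^{2k}$, which proves (a).

For (b), apply \eqref{eq:schur} together with
\[
\|\Lambda^kB-\Lambda^kB'\|_F\le\|B^{\otimes k}-B'^{\otimes k}\|_F\le k\,(2\sqrt m)^{k-1}\|B-B'\|_F .
\]

For (c), we have $\det(I-zP(B+tvu^\top))=f(z)\,(1-tz\,u^\top R(z)Pv)$. Differentiate at $t=0$. Up to sign, the coefficient of $z^{k-1}$ in the polynomial $f(z)\,u^\top R(z)Pv$ is $\Tr(\Lambda^kP\cdot X_k)$, where $X_k$ is the derivative of $\Lambda^k(B+tvu^\top)$. The operator $X_k$ first contracts with $u$, then applies $\Lambda^{k-1}B$, and then takes the wedge product with $v$. Hence $\|X_k\|_F\le\|u\|\|v\|\|\Lambda^{k-1}B\|_F$. By \eqref{eq:schur}, the coefficient has second moment at most
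\[
\|u\|^2\|v\|^2\sigma^{2k-2}\,\frac{k}{m-k+1}\le\|u\|^2\|v\|^2\sigma^{2k-2}\,\frac{k^2}{m}.
\]
Now use Minkowski's inequality and $\sum_{k\ge1}k(r\sigma)^{k-1}=(1-r\sigma)^{-2}$.
\end{proof}

\subsection{Bounding Shape Values: as if entries are i.i.d.}

In this subsection and the next, $W$ is centered and satisfies conditions 1--4. Shapes are fixed as $n\to\infty$.

\begin{lemma}\label{lem:shape}
Let $H$ be a connected shape with $v$ vertices.
\begin{enumerate}
\item[(a)] If $H$ has a vertex of degree one, then $\val(H)=0$.
\item[(b)] If $H$ is a bundle, then $|\val(H)|\le(1+o(1))n$.
\item[(c)] If $v\ge3$, then $\val(H)=o(n^{v/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), sum first over the label of that vertex, and use that $W$ is centered. Part (b) follows from (a) for a single edge, and from conditions 1 and 2 for two or more edges.

For (c), we may assume that all degrees are at least two. If $H$ is a cycle, then $\val(H)$ is the trace of a product of $v$ copies of $W$, some transposed or conjugated. So $|\val(H)|\le\|W\|_F^2\|W\|^{v-2}=o(n^{v/2})$.

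Suppose that $H$ is not a cycle. Replace all weights by their moduli. By condition 2, deleting an edge now costs at most a factor $1+o(1)$. Delete parallel edges until all multiplicities are at most two. The graph remains connected with minimum degree at least two. If it had only $v$ edges, it would be a cycle on $v\ge3$ vertices. It would then have no parallel edges, so nothing was deleted and $H$ is a cycle, contrary to assumption. We can therefore keep exactly a spanning tree and two further edges.

Every subgraph on $w$ vertices now has at most $w+1$ edges, and no edge is tripled. So every subgraph has a vertex of degree at most two. Sum out such vertices one at a time. By Cauchy--Schwarz and condition 3, summing out a vertex with $i\in\{0,1,2\}$ remaining edges costs at most $n^{1-i/2+o(1)}$, whatever the other labels are. Each of the $v+1$ edges is used once, so the total is at most $n^{v-(v+1)/2+o(1)}=o(n^{v/2})$.
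\end{proof}

A trace produces injective sums, and these need not vanish in the presence of a singleton. The next lemma shows that they pay for it.

\begin{lemma}[Singleton decay]\label{lem:singleton}
Let $H$ be any shape with $v$ vertices. Then $\inj(H)=\val(H)+O(n^{(v-1)/2})$. Consequently, $|\inj(H)|\le(1+o(1))n^{v/2}$, and $\inj(H)=o(n^{v/2})$ unless every component of $H$ is a bundle with at least two edges.
\end{lemma}

\begin{proof}
The value of a shape factorizes over its components. By Lemma~\ref{lem:shape}, any shape on $w$ vertices therefore has value $O(n^{w/2})$. By M\"obius inversion on each side, $\inj(H)-\val(H)$ is a fixed linear combination of values of shapes obtained from $H$ by merging vertices. Each of these has at most $v-1$ vertices. The last assertion follows by applying Lemma~\ref{lem:shape} to the components of $H$.
\end{proof}

\subsection{Deducing Trace Bounds from Shape Values}

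\begin{proposition}\label{prop:trace}
For every fixed $k\ge1$, $\ \limsup_{n\to\infty}\E\,|\Tr(PW)^k|^2\le2k^2$.
\end{proposition}

\begin{proof}
We have $\Tr(PW)^k=\sum_{i_1,\dots,i_k}\prod_tW[\pi(i_t),i_{t+1}]$, with indices taken cyclically. The squared modulus is a sum over indices $i_t$ with $t\in\mathbb Z_k\sqcup\mathbb Z_k$, where the factors from the second copy are conjugated.

Group the terms by the partition $\tau$ of $\mathbb Z_k\sqcup\mathbb Z_k$ that records which indices are equal, and let $b$ be its number of blocks. Define a shape $H_\tau$ with one row vertex and one column vertex for each block. Each position $t$ contributes an edge from the row vertex of its block to the column vertex of the block of $t+1$, marked if $t$ is in the second copy. The images under $\pi$ of $b$ distinct indices form a uniform tuple of distinct labels. Hence
\[
\E\,|\Tr(PW)^k|^2=\sum_\tau\frac{\inj(H_\tau)}{n(n-1)\cdots(n-b+1)} .
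\]
The shape $H_\tau$ has $2b$ vertices. By Lemma~\ref{lem:singleton}, each term has modulus at most $1+o(1)$, and is $o(1)$ unless all components of $H_\tau$ are bundles. In that case $t\sim t'$ if and only if $t+1\sim t'+1$.

It remains to count the partitions with this property. On each copy of $\mathbb Z_k$, such a partition is congruence modulo a divisor of $k$. If no block meets both copies, there are at most $k^2$ choices. Otherwise the two divisors agree, and the partition is determined by this divisor and an offset. This gives at most $k^2$ further choices.
\end{proof}

\subsection{Wrapping Up}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $W$ centered, so that $\|B-W\|_F=o(\sqrt n)$ and $\sigma(B)\le1+o(1)$. Write $T_k=\Tr(PB)^k$. By Newton's identities, $T_k$ is a fixed polynomial in $\Delta_1(B),\dots,\Delta_k(B)$. Parts (a) and (b) of Lemma~\ref{lem:schur} then show that $T_k-\Tr(PW)^k\to0$ in probability for each fixed $k$.

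Fix $r<r'<1$. For a fixed integer $L$, set
\[
g_L(z)=\sum_{k\le L}\frac{T_kz^k}{k},\qquad \Gamma_L=\sum_{k\le L}\frac{|T_k|\,r'^k}{k},\qquad F=\sum_k|\Delta_k(B)|\,r'^k .
\]
Lemma~\ref{lem:schur}(a) gives $\limsup\E F\le1/(1-r')$. By Proposition~\ref{prop:trace}, $\Gamma_L$ differs by $o(1)$ in probability from a variable of mean at most $\sqrt2/(1-r')+o(1)$. So there is a constant $K$, \emph{independent of $L$}, such that $F,\Gamma_L\le K$ with probability at least $1-\delta$ for all large $n$.

Near zero, $f(z)=\exp(-\sum_kT_kz^k/k)$. Thus $fe^{g_L}-1$ vanishes to order $L+1$ at zero. On the event above, its modulus is at most $Ke^K+1$ for $|z|\le r'$. The Schwarz lemma gives
\[
|f(z)e^{g_L(z)}-1|\le(Ke^K+1)(r/r')^{L+1}\qquad(|z|\le r).
\]
Choose $L$ so that the right side is at most $1/2$. Then $|f|\ge e^{-K}/2$ on the disc $|z|\le r$. The zeros of $f$ are the reciprocals of the nonzero eigenvalues of $PB$, so the bound on $\lambda(PQ)$ follows.
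\end{proof}

\section{Matching Lower Bounds from Resolvent Bounds}

\subsection{Our Results}

\begin{theorem}\label{thm:lower}
Fix $d\ge2$. For each $n$, let $Q$ be any $0/1$ matrix with all row and column sums equal to $d$. Then $\lambda(PQ)\to\sqrt d$ in probability.
\end{theorem}

\begin{theorem}\label{thm:digraph}
Let $1\le d=d(n)\le n-1$ and $A\sim D_d(n)$. Then $\lambda(A)/\sqrt{d(1-d/n)}\to1$ in probability.
\end{theorem}

Until the proof of Theorem~\ref{thm:digraph}, the degree $d$ and the matrices $Q$ are fixed as in Theorem~\ref{thm:lower}. We set
\[
B=\frac{Q-dJ/n}{\sqrt d},\qquad M=PB,\qquad R=R(z)=(I-zM)^{-1},\qquad T_k=\Tr M^k .
\]
The matrix $Q$ is $\sqrt d$-flat with $W=B$, because the rows and columns of $B$ have norm at most $1$ and $\|B\|\le\sqrt d$. So Theorem~\ref{thm:upper} gives the upper bound. Note also that $\sigma(B)\le1$.

\subsection{Technical Overview}

If the spectral radius of $M$ is at most $1-\epsilon$, then $|T_k|\le n(1-\epsilon)^k$. It therefore suffices to show that $|T_k|\ge n^{-0.7}$ for some $k\ge K\log n$, where $K$ is an arbitrarily large constant.

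Swapping two rows changes $T_k/k$, to first order, by a combination of four entries of $M^k$. We will show that this combination has size at least $n^{-1/2-o(1)}$. A similar statement is easy just below $k=\log_dn$, because the entries come from integer walk counts. We then increase $k$ in steps of order $\log n$. In each step we resample the out-tree of a vertex, which writes an entry of a higher power as a normalized sum of independent entries of a lower power.

Every error term is a product of two resolvent entries, so it is $n^{-1+c}$ for a small $c$, far below the signal. The exponent does not depend on the radius $r<1$ at which we evaluate the resolvent. Taking $r$ close to $1$ is what lets us reach any $K$.

We use the Littlewood--Offord inequality of Erd\H{o}s \cite{Erd45} in the following form. \emph{Suppose at least $h$ numbers in a real sequence have absolute value at least $t$. Then the sum over a uniformly random subset of the sequence lies in any given interval of length $\ell$ with probability $O((1+\ell/t)/\sqrt h)$.}

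\subsection{Rewiring a Few Rows}

We write $X\prec Y$ if $\Pr[|X|>n^\eta Y]\to0$ for every fixed $\eta>0$. For a function of $z$, the bound refers to its supremum on the disc $|z|\le r$, where $r\in(0,1)$ is fixed. By Theorem~\ref{thm:upper}, $R$ is analytic on this disc with high probability.

\begin{lemma}\label{lem:iso}
Let $\mathcal F$ be a list of pairs of vectors with $\ell_1$-norms $O(1)$, chosen independently of $\pi$. Then
\[
\sum_{(u,v)\in\mathcal F}\ \sup_{|z|\le r}|u^\top RPv|^2\prec|\mathcal F|/n .
\]
\end{lemma}

\begin{proof}
We have $u^\top RPv=(\Pi u)^\top RP(\Pi v)+(\one^\top u)(\one^\top v)/n$. Apply Lemma~\ref{lem:schur}(c) and Markov's inequality. Then divide by $|f|^2$, using $1/f\prec1$ from Theorem~\ref{thm:upper}.
\end{proof}

The rows and columns of $B$ have $\ell_1$-norm $O(1)$. We will use the lemma together with the identities
\begin{equation}\label{eq:res}
R=I+zRPB,\qquad MR=RPB .
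\end{equation}

Let $x_1,\dots,x_s$ be distinct vertices and $y_1,\dots,y_s$ distinct labels, all chosen independently of $\pi$, with $s=O(n^{1/20})$. The event $\mathcal D$ that $\pi(x_i)\ne y_l$ for all $i,l$ has probability $1-O(s^2/n)$. On $\mathcal D$, define the \emph{rewired permutation} $\pi'$ by exchanging the values of $\pi$ at $x_i$ and at $u_i=\pi^{-1}(y_i)$, for every $i$. We mark the objects associated with $\pi'$ by a prime.

\begin{lemma}\label{lem:rewire}
Given the $x_i$, the $y_i$ and $\mathcal D$, the permutation $\pi'$ is uniform subject to $\pi'(x_i)=y_i$ for all $i$. Moreover $M'=M+UV$, where column $i$ of $U$ is $e_{x_i}-Pe_{y_i}$ and row $i$ of $V$ is $e_{y_i}^\top B-e_{x_i}^\top M$. Finally,
\[
VRU=N+E(z),\qquad N[i,l]=Q[y_i,x_l]/\sqrt d,\qquad\|E\|_F\prec s/\sqrt n .
\]
\end{lemma}

\begin{proof}
Each admissible $\pi'$ has exactly one preimage for each choice of distinct $u_1,\dots,u_s$ outside $\{x_1,\dots,x_s\}$. This proves the first claim. The second holds because $M'$ is $M$ with rows $x_i$ and $u_i$ exchanged, and $Pe_{y_i}=e_{u_i}$.

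On $\mathcal D$ we have $P[x_i,y_l]=0$. So \eqref{eq:res} shows that the $(i,l)$ entry of $VRU$ is
\[
B[y_i,x_l]+z(BRPB)[y_i,x_l]-(BRP)[y_i,y_l]-(RPB)[x_i,x_l]+z^{-1}(RP)[x_i,y_l].
\]
The first term is $N[i,l]-\sqrt d/n$. Lemma~\ref{lem:iso} bounds the other four on the circle $|z|=r$. The maximum principle extends the bound on $E$ to the disc.
\end{proof}

\subsection{Verification of Spread Entries}

For vertices $a,a',b,b'$, write $\alpha=e_a-e_{a'}$ and $\beta=e_b-e_{b'}$.

\begin{definition}[Spread power]
A sequence $k=k(n)\ge1$ is \emph{spread} if the following holds for every fixed $\eta>0$. With high probability over $\pi$ and independent uniform $b,b'$, at least $n^{2-\eta}$ pairs $(a,a')$ satisfy $|\alpha^\top M^k\beta|\ge n^{-1/2-\eta}$.
\end{definition}

\begin{lemma}[First spread power]\label{lem:base}
The power $k_0=\lfloor\log_d(n/\log n)\rfloor$ is spread.
\end{lemma}

\begin{proof}
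Write $k=k_0$, $w=(PQ)^ke_b$ and $w'=(PQ)^ke_{b'}$. These are nonnegative integer vectors with coordinate sum $d^k$. We have
\[
M^k\beta=d^{-k/2}(w-w'),\qquad\|w\|^2=d^k\|M^ke_b\|^2+d^{2k}/n .
\]
The entry $M^k[a,b]$ is the coefficient of $z^{k-1}$ in $(RPB)[a,b]$. Lemma~\ref{lem:iso} and Cauchy's estimate give $\|M^ke_b\|^2\prec r^{-2k}$. Since $r<1$ is arbitrary, we get $\|w\|^2\prec n$.

The average of $\langle w,w'\rangle$ over $b'$ is $d^{2k}/n\le d^k/\log n$. So with high probability, $w$ has mass at least $d^k/2$ on the set $S=\{a:w(a)>0=w'(a)\}$. By Cauchy--Schwarz,
\[
|S|\ge\frac{d^{2k}}{4\|w\|^2}\ge n^{1-\eta/2}
\]
with high probability. At least $n/2$ vertices $a'$ have $w(a')=w'(a')=0$. For such $a'$ and any $a\in S$, we have $\alpha^\top M^k\beta\ge d^{-k/2}\ge n^{-1/2}$.
\end{proof}

\begin{lemma}[Propagation]\label{lem:step}
Let $k=O(\log n)$ be spread, and put $j=\lfloor\frac1{20}\log_dn\rfloor$. Let $b,b'$ be independent and uniform. Let $(a,a')$ be either an independent uniform pair or equal to $(b,b')$. In both cases, for every fixed $\eta>0$,
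\begin{equation}\label{eq:smallball}
\Pr\big[\,|\alpha^\top M^{k+j}\beta|\le n^{-1/2-\eta}\,\big]\to0 .
\end{equation}
In particular, $k+j$ is spread.
\end{lemma}

\begin{proof}
It suffices to treat $\eta<1/100$. Fix $r<1$ so close to $1$ that $r^{-(k+j)}\le n^{1/20}$ for large $n$.

\emph{Resampling a tree.} Independently of $\pi$, grow a tree of depth $j$ from the root $a$. Each of its vertices $x$, including the leaves, receives a fresh uniform label $y_x\in[n]$. If $x$ has depth less than $j$, its children are the $d$ columns in which row $y_x$ of $Q$ has a one. The tree has $d^j$ leaves and $s=O(n^{1/20})$ vertices.

Call the outcome \emph{clean} if all of the following hold:
\begin{itemize}
\item the tree vertices are distinct and different from $a'$, and the labels are distinct;
\item no row $y_x$ has a one in column $b$ or $b'$;
\item no row $y_x$ has a one in a column of the tree other than the children of $x$.
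\end{itemize}
A fresh label has a one in a given set of $O(s)$ columns with probability $O(s/n)$. Hence the outcome is clean with probability $1-O(s^2/n)$.

For a clean outcome, rewire $\pi$ so that $\pi'(x)=y_x$ throughout the tree. Compare this with exploring a uniform permutation from $a$ in the same way. There, each clean outcome has probability at least $n^{-s}$, and the rest of the permutation is uniform. So by Lemma~\ref{lem:rewire}, the law of $(\pi',a,a',b,b')$ is within $o(1)$ of that of $(\pi,a,a',b,b')$ in total variation. It suffices to prove \eqref{eq:smallball} for $M'$.

\emph{Expanding the resolvent.} We index the $s$ rewired rows by the tree vertices. For a clean outcome, $\sqrt d\,N$ is the parent-to-child adjacency matrix of the tree. Thus $\|N\|\le1$ and
\[
e_a^\top(I-zN)^{-1}=\sum_x(z/\sqrt d)^{\mathrm{depth}(x)}e_x^\top .
\]
Cleanness also gives $\alpha^\top e_x=1[x=a]$ and $e_{y_x}^\top B\beta=0$. By \eqref{eq:res} and Lemma~\ref{lem:iso},
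\[
\|\alpha^\top RU-e_a^\top\|\prec\sqrt{s/n},\qquad\|VR\beta\|\prec\sqrt{s/n}.
\]
With high probability, $I-zN-zE$ has a bounded inverse on the disc $|z|\le r$. The Woodbury identity $R'=R+zRU(I-zN-zE)^{-1}VR$ then gives
\[
\alpha^\top R'\beta=\alpha^\top R\beta+z\sum_x(z/\sqrt d)^{\mathrm{depth}(x)}\big(e_{y_x}^\top BR\beta-e_x^\top MR\beta\big)+\mathcal E(z),
\]
where $\mathcal E$ is analytic on the disc and $\mathcal E\prec s^{3/2}/n$.

Extract the coefficient of $z^{k+j}$, and note that $e_y^\top B=e_{\pi^{-1}(y)}^\top M$. By Cauchy's estimate, with high probability,
\begin{equation}\label{eq:sum}
\alpha^\top M'^{\,k+j}\beta=c+d^{-j/2}\sum_{x\text{ leaf}}\xi_x+O(n^{-0.8}),\qquad\xi_x=(M^k\beta)\big(\pi^{-1}(y_x)\big).
\end{equation}
Here $c$ depends only on $\pi$, on $a,a',b,b'$, and on the labels of the internal vertices.

\emph{Anticoncentration.} We bound the probability that the first two terms of \eqref{eq:sum} have a small sum, without conditioning on cleanness. Fix the data that determine $c$. The $\xi_x$ are then independent uniformly chosen coordinates of $M^k\beta$. Generate each one by drawing two independent copies and choosing between them with a fair coin.

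Put $p=n^{-\eta/3}$ and $t=n^{-1/2-\eta/3}$. Since $k$ is spread and $pd^j\to\infty$, with high probability the two copies differ by at least $t$ for at least $pd^j/2$ leaves. Apply the Littlewood--Offord inequality to the coins, with $\ell=4d^{j/2}n^{-1/2-\eta}$. It shows that $|c+d^{-j/2}\sum_x\xi_x|\le2n^{-1/2-\eta}$ has conditional probability
\[
O\Big(\frac{1+\ell/t}{\sqrt{pd^j}}\Big)=O\big((pd^j)^{-1/2}+n^{-\eta/2}\big)=o(1).
\]
Together with \eqref{eq:sum}, this proves \eqref{eq:smallball}. In the independent case, Markov's inequality shows that with high probability at least half of the pairs $(a,a')$ have $|\alpha^\top M^{k+j}\beta|>n^{-1/2-\eta}$. So $k+j$ is spread.
\end{proof}

\subsection{Wrapping Up}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $K>0$. Choose a constant $h\ge1$ such that $k=k_0+hj\ge K\log n$ for large $n$. Define
\[
\psi(x,u)=(e_x-e_u)^\top M^k(e_x-e_u).
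\]
Start from Lemma~\ref{lem:base} and apply Lemma~\ref{lem:step} $h$ times, the last time with $(a,a')=(b,b')$. This shows that $|\psi(x,u)|\ge n^{-0.6}$ with high probability for independent uniform $x,u$.

Let $s=\lceil\log n\rceil$. Draw $x_1,y_1,\dots,x_s,y_s$ independently and uniformly from $[n]$, and draw an independent uniform subset $S\subseteq[s]$. With high probability, the $x_i$ are distinct, the $y_i$ are distinct, and $Q[y_i,x_l]=0$ for all $i,l$. Rewire $\pi$ using the pairs with $i\in S$. By Lemma~\ref{lem:rewire}, the law of $\pi'$ is within $o(1)$ of uniform in total variation. Since $N=0$, we also have $f'=f\cdot\det(I-zE)$, and
\[
\log\det(I-zE)=-z\Tr(VRU)+O(\|E\|_F^2).
\]
With $u_i=\pi^{-1}(y_i)$, the trace is $\Tr(VRU)=-\sum_{i\in S}(e_{x_i}-e_{u_i})^\top MR\,(e_{x_i}-e_{u_i})$.

Fix $r<1$ with $r^{-k}\le n^{1/20}$, and compare the coefficients of $z^k$ in $\log f'$ and $\log f$. With high probability,
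\[
\frac{T'_k}{k}=\frac{T_k}{k}-\sum_{i\in S}\psi(x_i,u_i)+O(n^{-0.9}).
\]
Given $\pi$, the pairs $(x_i,u_i)$ are uniform. So with high probability, at least $s/2$ of the $s$ numbers $\psi(x_i,u_i)$ have absolute value at least $n^{-0.6}$. If $|T'_k|\le n^{-0.7}$, then their sum over $S$ lies in an interval of length $n^{-0.6}$ that does not depend on $S$. By the Littlewood--Offord inequality, this has probability $O(s^{-1/2})+o(1)$.

Therefore $|T_k|>n^{-0.7}$ with high probability. Since $|T_k|\le n\,(\lambda(PQ)/\sqrt d)^k$, we obtain
\[
\lambda(PQ)\ge\sqrt d\;n^{-1.7/k}\ge\sqrt d\,e^{-2/K}.
\]
As $K$ is arbitrary, this matches the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:digraph}]
Replacing $A$ by $J-A$ does not change $\lambda$, so assume $d\le n/2$. Put $\theta=\sqrt{d(1-d/n)}$ and $W=(A-dJ/n)/\theta$.

Every row and column of $W$ has norm exactly $1$, which gives conditions 1--3. For $d\le\sqrt n$, condition 4 follows from $\|W\|\le d/\theta\le\sqrt{2d}$. For $\sqrt n\le d\le n/2$, Tikhomirov and Youssef \cite{TY19} show that $\|A-dJ/n\|=O(\sqrt d)$ with high probability, which again gives condition 4. The rows of $A$ are exchangeable, so Theorem~\ref{thm:upper} gives the upper bound.

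For the lower bound, pass to a subsequence along which $d$ is constant or tends to infinity. If $d=1$, all eigenvalues have modulus $1$. If $d\ge2$ is constant, apply Theorem~\ref{thm:lower} conditionally on $A$, and use that $PA$ has the law of $A$. If $d\to\infty$, the empirical eigenvalue distribution of $A/\theta$ converges in probability to the uniform law on the unit disc, by \cite{Coo19} for $d\ge\log^{96}n$ and by \cite{LLTTY21} for smaller $d$. This forces $\lambda(A)\ge(1-o(1))\theta$.
\end{proof}

\appendix
\section{Deferred Verification for Stochastic Matrices}\label{app}

\begin{corollary}
\begin{enumerate}
\item[(a)] Let $X$ have i.i.d.\ nonnegative entries from a fixed law with mean $\mu$ and variance $\varsigma^2\in(0,\infty)$. Let $Q$ be obtained by dividing each row by its sum, with any zero row replaced by the uniform row. Then $\sqrt n\,\lambda(Q)\le\varsigma/\mu+o(1)$ with high probability. If the law has a bounded density, then $\sqrt n\,\lambda(Q)\to\varsigma/\mu$ in probability.
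\item[(b)] If $Q$ is uniform on the polytope of doubly stochastic matrices, then $\sqrt n\,\lambda(Q)\to1$ in probability.
\end{enumerate}
\end{corollary}

\begin{proof}
The lower bounds follow from the circular laws for $\sqrt n\,Q$. The limit is uniform on the disc of radius $\varsigma/\mu$ in case (a) with bounded density \cite{BCC12}, and on the unit disc in case (b) \cite{Ngu14}. In both cases the rows are exchangeable, so it remains to verify flatness in probability.

(a) Put $\theta=\varsigma/(\mu\sqrt n)$ and $Y=(X-\mu J)/\varsigma$. Let $D$ be the diagonal matrix of row sums of $X$. A finite variance implies $\|n\mu D^{-1}-I\|\to0$ in probability \cite[Lemma~2]{BY93}. Since $J\Pi=0$, with high probability
\[
\Pi Q\Pi/\theta=\Pi\,(n\mu D^{-1})\,Y\,\Pi/\sqrt n .
\]
Obtain $Y'$ by truncating the entries of $Y$ at modulus $n^{1/8}$ and subtracting their expectation, and set $W=Y'/\sqrt n$. As $\E(Y[1,1]-Y'[1,1])^2\to0$, we have $\|\Pi(Q/\theta-W)\Pi\|_F=o(\sqrt n)$ in probability.

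Condition 2 is immediate. By Hoeffding's inequality, all rows and columns of $W$ have norm at most $1+o(1)$ with high probability, which gives conditions 1 and 3. Finally, $\E\|W\|^4\le\E\Tr(WW^\top)^2=O(n)$, which gives condition 4.

(b) Put $\theta=1/\sqrt n$, $Y=nQ-J$ and $W=Y/\sqrt n$. Each $nQ[i,j]$ is nonnegative and log-concave with mean $1$, so these variables have uniformly exponential tails. Hence $\max_{i,j}|Y[i,j]|=O(\log n)$ with high probability, which gives conditions 2 and 3.

The entries of a fixed $2\times2$ block of $nQ$ converge jointly to independent exponential variables of mean $1$ \cite{CDS10}. By the tail bound, their joint moments converge too. Exchangeability of the rows and of the columns now shows that $\|W\|_F^2/n\to1$ in $L^2$, which is condition 1. It also shows that
\[
\E\Tr(WW^\top)^2=(n-1)^2\,\E\big[Y[1,1]\,Y[1,2]\,Y[2,1]\,Y[2,2]\big]+O(n)=o(n^2),
\]
which gives condition 4.
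\end{proof}

\end{document}
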